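\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\let\Re\undefined
\let\Im\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\sj}{\mathsf j}
\newcommand{\sK}{\mathsf K}
\newcommand{\sS}{\mathsf S}

\title{Universality limits for matrix valued orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
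\maketitle

\begin{abstract}
We determine the local behavior of matrix valued orthogonal polynomials (MVOPs) and their Christoffel--Darboux kernels at points where the orthogonality measure has a positive definite derivative. In the scalar case the only possible limit is the sine kernel. In the matrix case we show that the limits are exactly the kernels built from two entire inner matrix functions with reciprocal determinants. All of them occur for a single measure that is a scalar Chebyshev weight near the point, so universality is not a local property. A limit on the scale $1/n$ along all degrees must be a non-commutative sine kernel, and it exists almost everywhere when the recurrence coefficients are ergodic. For regular measures, which include all a.e.\ positive definite weights on $[-1,1]$, we obtain the ordinary sine kernel almost everywhere without a Szeg\H{o} condition, and the zeros locally form interlacing arithmetic progressions.
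\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

We study how matrix valued orthogonal polynomials (MVOPs) of large degree behave inside the support of their orthogonality measure $\mu$. The measure has size $r\times r$ and is subject only to the following conditions.

\begin{assumption}\label{ass}
\begin{itemize}
\item[(a)] $\mu$ is a positive semidefinite matrix valued measure on $\R$ with finite moments.
\item[(b)] $\|f\|_\mu^2=\int f\,d\mu\,f^*>0$ for every non-zero row vector polynomial $f$.
\end{itemize}
\end{assumption}

The monic MVOPs $P_n$ satisfy $\int P_n\,d\mu\,P_m^*=\delta_{n,m}\Gamma_n$. The orthonormal MVOPs $p_n$ are equal to $\Gamma_n^{-1/2}P_n$ up to a unitary factor on the left. They satisfy
\begin{equation}\label{rec}
zp_j(z)=A_{j+1}p_{j+1}(z)+B_jp_j(z)+A_j^*p_{j-1}(z),\qquad p_{-1}=0,
\end{equation}
with $A_j$ invertible and $B_j$ Hermitian, see \cite{DPS}. The Christoffel--Darboux kernel is
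\[
K_n(z,w)=\sum_{j=0}^{n-1}p_j(w)^*p_j(z).
\]

For weights in the Szeg\H{o} class, Aptekarev and Nikishin \cite{AN} described $P_n$ on the support in the mean square sense. Pointwise formulas were found by Dea\~no, Kuijlaars and Rom\'an \cite{DKR}, who applied the Riemann--Hilbert method to Jacobi weights with an analytic matrix factor. In one of their $2\times2$ examples the zeros of $\det P_n$ split into two families, and in the other they form close pairs. Later work covers exponential weights \cite{DR}, several intervals \cite{Lah}, and a class of non-scalar varying weights \cite{Alv}. These pointwise results all depend on analyticity of the weight.

For $r=1$ there is a local theory that needs no analyticity. M\'at\'e, Nevai and Totik \cite{MNT} and Totik \cite{Tot00} found the almost everywhere limit of $K_n(x,x)/n$ for regular measures that satisfy a local Szeg\H{o} condition. Lubinsky \cite{Lub} proved convergence of the rescaled kernel to the sine kernel for regular measures on $[-1,1]$ at points where the weight is positive and continuous. This was extended to other supports, and to almost every point under a local Szeg\H{o} condition, in \cite{Fin,Sim,Tot09}. It implies that the zeros are asymptotically equally spaced \cite{LL}. Avila, Last and Simon \cite{ALS} treated ergodic recurrence coefficients. Eichinger, Luki\'c and Simanek \cite{ELS} then removed all global assumptions, and Eichinger, Luki\'c and Woracek \cite{ELW} gave necessary and sufficient conditions. In particular, a positive derivative of the measure at one point forces the sine kernel at that point.

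We are not aware of a counterpart of this theory for $r\ge2$. The proofs in \cite{ELS,ELW} rest on de Branges' theorem that a $2\times2$ canonical system is determined by its Weyl function. For larger systems this uniqueness fails, see \cite{AD}.

Our results show that the conclusion fails as well, and they say what replaces it. We classify all limits of the kernel, we identify those that can occur along the full sequence of degrees, and we prove convergence almost everywhere for regular measures and for ergodic coefficients. The idea of rescaling transfer matrices is taken from \cite{ALS,ELS,ELW}. In place of de Branges' theorem we use a short argument based on Liouville's theorem. We do not treat endpoints, or points where the derivative of $\mu$ is a singular matrix.

Throughout, $\mu$ satisfies Assumption \ref{ass}. We write $I$ for the identity matrix, $\|X\|$ for the operator norm, $X^{-*}=(X^*)^{-1}$, and $X=\Re X+i\Im X$ with Hermitian $\Re X$ and $\Im X$. Convergence of functions of $z$ and $w$ is uniform on compact sets.

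\subsection{Bulk points and limiting kernels}

\begin{definition}
A point $\xi\in\R$ is a \emph{bulk point} if the limits
\[
W(\xi)=\lim_{h\downarrow0}\frac{\mu([\xi,\xi+h])}{h}=\lim_{h\downarrow0}\frac{\mu([\xi-h,\xi])}{h}
\]
exist, are equal, and are positive definite.
\end{definition}

Up to a null set, the bulk points are the points where the density of the absolutely continuous part of $\mu$ is invertible. At a bulk point we consider, for $\tau>0$,
\begin{equation}\label{Ldef}
L_{n,\tau}(z,w)=\frac1\tau\,W(\xi)^{1/2}K_n\Big(\xi+\frac z\tau,\xi+\frac w\tau\Big)W(\xi)^{1/2}.
\end{equation}

\begin{definition}
An \emph{inner pair} $\Theta=(\Theta_+,\Theta_-)$ consists of two entire $r\times r$ matrix functions such that
\begin{itemize}
\item[(a)] $\Theta_\pm(0)=I$, and $\Theta_\pm(x)$ is unitary for real $x$,
\item[(b)] $\|\Theta_\pm(z)\|\le1$ for $\pm\Im z>0$,
\item[(c)] $\det\Theta_+(z)\det\Theta_-(z)=1$.
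\end{itemize}
Its kernel is
\[
\sK_\Theta(z,w)=\frac{\Theta_+(w)^*\Theta_+(z)-\Theta_-(w)^*\Theta_-(z)}{2\pi i(z-\overline w)}.
\]
\end{definition}

These kernels are familiar from the theory of vector valued de Branges spaces \cite{AD}.

\subsection{Classification of the limits}

Our first result uses nothing about $\mu$ beyond its derivative at one point.

\begin{theorem}\label{thm:class}
Let $\xi$ be a bulk point. Suppose that $\tau_k\to\infty$ and $K_{n_k}(\xi,\xi)=\mathcal O(\tau_k)$. Then every subsequence has a further subsequence along which
\[
L_{n_k,\tau_k}\to\sK_\Theta
\]
for some inner pair $\Theta$. It can be chosen so that, in addition,
\begin{equation}\label{Plim}
X_kP_{n_k}\Big(\xi+\frac z{\tau_k}\Big)W(\xi)^{1/2}\to\Theta_+(z)-U\Theta_-(z)
\end{equation}
with invertible matrices $X_k$ and a unitary matrix $U$.
\end{theorem}

The proof is in Section \ref{sec41}. The next theorem shows that the list of limits cannot be shortened, however smooth the measure is near $\xi$.

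\begin{theorem}\label{thm:all}
For every $r$ there is a measure
\[
d\mu=\frac2\pi\sqrt{1-x^2}\,I\,\mathbf 1_{[-1,1]}(x)\,dx+d\eta,
\]
with $\eta$ a sum of point masses in $(1,\infty)$, that satisfies Assumption \ref{ass} and has the following property. For every inner pair $\Theta$ there are $n_k\to\infty$ and $\tau_k\to\infty$ such that $L_{n_k,\tau_k}\to\sK_\Theta$ at $\xi=0$.
\end{theorem}

The proof is in Section \ref{sec42}.

\begin{remark}
A scalar function with the properties of $\Theta_+$ has the form $e^{iaz}$ with $a\ge0$. For $r=1$, Theorem \ref{thm:class} therefore gives the sine kernel, as in \cite{ELS,ELW}. For general $r$ we get $\det\Theta_\pm=e^{\pm iaz}$ and $\tr\sK_\Theta(x,x)=a/\pi$. So the total density is always constant on the microscopic scale. The matrix $\sK_\Theta(x,x)$ need not be constant. An example is $\Theta_\pm=e^{\pm izX'}e^{\pm izX}$ with positive definite $X$ and $X'$ that do not commute.
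\end{remark}

\subsection{Regular measures and zeros}

Suppose that $E=\operatorname{supp}\mu$ is compact and has positive capacity. Let $g$ be its Green function with pole at infinity. It is the Poisson integral of its values on $\R$, and we put
\begin{equation}\label{rhodef}
\rho(\xi)=\lim_{y\downarrow0}\frac{g(\xi+iy)}{\pi y}=\frac1{\pi^2}\int_\R\frac{g(x)}{(x-\xi)^2}\,dx\in(0,\infty].
\end{equation}
Almost everywhere on $E$ this is the density of the absolutely continuous part of the equilibrium measure. As in \cite{DPS,ST}, we call $\mu$ \emph{regular} if
\[
\lim_{n\to\infty}(\det\Gamma_n)^{1/(2rn)}=\capa E.
\]

\begin{theorem}\label{thm:reg}
Let $\mu$ have compact support. The following statements hold at almost every bulk point $\xi$. They also hold at every bulk point near which $d\mu\ge cI\,dx$ for some $c>0$.
\begin{itemize}
\item[\rm(a)] $\rho=\rho(\xi)$ is finite, $L_{n,n}(0,0)$ is bounded, and all its limit points are $\ge\rho I$.
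\item[\rm(b)] If $\mu$ is regular, then
\begin{equation}\label{sine}
\lim_{n\to\infty}\frac1nK_n\Big(\xi+\frac zn,\xi+\frac wn\Big)=\frac{\sin\pi\rho(z-\overline w)}{\pi(z-\overline w)}\,W(\xi)^{-1}.
\end{equation}
\end{itemize}
\end{theorem}

No Szeg\H{o} condition is assumed, not even locally, and $E$ need not contain an interval. Part (a) also shows that the measure of Theorem \ref{thm:all} must have unbounded support, since otherwise every non-zero limit of $L_{n,\tau}(0,0)$ would be invertible.

The zeros of $\det P_n$ are real. We list them with multiplicity as $\cdots\le x_{-1,n}<\xi\le x_{0,n}\le x_{1,n}\le\cdots$.

\begin{corollary}\label{cor:zeros}
In the situation of Theorem \ref{thm:reg}(b) there are invertible matrices $X_n$ and unitary matrices $U_n$ such that
\begin{equation}\label{Pasymp}
X_nP_n\Big(\xi+\frac zn\Big)W(\xi)^{1/2}=e^{i\pi\rho z}I-e^{-i\pi\rho z}U_n+o(1).
\end{equation}
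For every fixed $k\in\mathbb Z$ we have $\lim_{n\to\infty}n\rho\,(x_{k+r,n}-x_{k,n})=1$.
\end{corollary}

Thus the zeros near $\xi$ form $r$ arithmetic progressions with a common step. Their relative position is given by the eigenvalues of $U_n$. Theorem \ref{thm:reg} and Corollary \ref{cor:zeros} are proved in Section \ref{sec43}.

\subsection{The non-commutative sine kernel}

For positive semidefinite $H_+$ and $H_-$ with equal traces, $\Theta_\pm=e^{\pm i\pi zH_\pm}$ is an inner pair. Its kernel is
\[
\sS_{H_+,H_-}(z,w)=\frac{e^{i\pi(z-\overline w)H_+}-e^{-i\pi(z-\overline w)H_-}}{2\pi i(z-\overline w)}.
\]
It splits into scalar kernels in a constant orthonormal basis only if $H_+$ and $H_-$ commute. To describe $H_\pm$ we use
\[
M(z)=\int\frac{d\mu(x)}{x-z},\qquad\psi_j(z)=\int\frac{p_j(x)\,d\mu(x)}{x-z}.
\]

\begin{theorem}\label{thm:nc}
Let $\xi$ be a bulk point.
\begin{itemize}
\item[\rm(a)] If $L_{n,n}$ converges as $n\to\infty$, then its limit is of the form $\sS_{H_+,H_-}$.
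\item[\rm(b)] Suppose that $M(\xi+i0)$ exists, and that the two limits
\begin{equation}\label{Hdef}
H_\pm=\lim_{n\to\infty}\frac1{2\pi^2n}\sum_{j=0}^{n-1}W(\xi)^{-1/2}\psi_j(\xi\pm i0)^*\psi_j(\xi\pm i0)W(\xi)^{-1/2}
\end{equation}
exist. Then $L_{n,n}\to\sS_{H_+,H_-}$.
\end{itemize}
\end{theorem}

Now let $\sigma$ be an ergodic measure preserving map of a probability space $(\Omega,\mathbb P)$. Let $A$ and $B$ be bounded measurable matrix functions on $\Omega$, with $A$ invertible and $B$ Hermitian. We denote by $\mu_\omega$ the measure with $p_0=I$ and recurrence coefficients $A_j=A(\sigma^j\omega)$, $B_j=B(\sigma^j\omega)$.

\begin{theorem}\label{thm:erg}
For almost every $\omega$ and almost every bulk point of $\mu_\omega$, the limits \eqref{Hdef} exist and are positive definite, and $L_{n,n}\to\sS_{H_+,H_-}$.
\end{theorem}

For $r=1$ this is the universality theorem of \cite{ALS}. The proofs of Theorems \ref{thm:nc} and \ref{thm:erg} are in Section \ref{sec44}.

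\section{Two examples}

\subsection{Weights on $[-1,1]$}

Let $\mu$ be supported on $[-1,1]$, with an arbitrary singular part and with a density $W$ that is positive definite almost everywhere. Let $\gamma_n$ be the squared norm of the monic orthogonal polynomial for the scalar weight $\|W(x)^{-1}\|^{-1}$. For a unit row vector $e$ the polynomial $eP_ne^*$ is monic, so $\Gamma_n\ge\gamma_nI$. The Erd\H{o}s--Tur\'an criterion \cite{ST} gives $\gamma_n^{1/(2n)}\to\frac12$. Comparison with the monic Chebyshev polynomial gives $\Gamma_n\le4^{1-n}\mu(\R)$ for $n\ge1$.

Hence $\mu$ is regular, and \eqref{sine} and \eqref{Pasymp} hold almost everywhere with $\rho(\xi)=1/(\pi\sqrt{1-\xi^2})$. For the weights of \cite{DKR} they hold at every point of $(-1,1)$. The two families of zeros and the close pairs found there correspond to separated and to merging eigenvalues of $U_n$.

\subsection{Two chains coupled at the boundary}

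Take $r=2$, $p_0=I$, and
\[
A_j=A=\begin{pmatrix}1&0\\0&4\end{pmatrix},\quad B_j=0\quad(j\ge1),\qquad B_0=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Let $\Lambda(z)$ be the diagonal contraction with $A(\Lambda+\Lambda^{-1})=zI$. Then $M=(B_0-z+A\Lambda)^{-1}$ and $\psi_j=\Lambda^jM$. It follows that $\mu$ has an analytic and positive definite density on $(-2,2)$. At $\xi=0$ we have $\Lambda(\pm i0)=\mp iI$ and
\[
M(i0)=\frac15\begin{pmatrix}4i&1\\1&i\end{pmatrix},\qquad W(0)=\frac1{5\pi}\begin{pmatrix}4&0\\0&1\end{pmatrix}.
\]
Theorem \ref{thm:nc}(b) gives $L_{n,n}\to\sS_{H_+,H_-}$ with
\[
H_\pm=\frac1{40\pi}\begin{pmatrix}17&\mp6i\\ \pm6i&8\end{pmatrix}.
\]
The eigenvalues $\frac1{2\pi}$ and $\frac1{8\pi}$ of both matrices are the equilibrium densities of $[-2,2]$ and $[-8,8]$ at the origin. The two matrices do not commute. So a compactly supported real symmetric measure, analytic near $\xi$, can have a limit that is not a direct sum of sine kernels.

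\section{Local analysis}

Replacing $\mu$ by $W(\xi)^{-1/2}\mu W(\xi)^{-1/2}$ replaces $p_j$ by $p_jW(\xi)^{1/2}$ and $\psi_j$ by $\psi_jW(\xi)^{-1/2}$. It does not change $L_{n,\tau}$, or regularity. In Sections \ref{sec31}--\ref{sec33} we therefore assume that $\xi$ is a bulk point with $W(\xi)=I$.

\subsection{Transfer matrices}\label{sec31}

Put
\[
q_j(z)=\int\frac{p_j(x)-p_j(z)}{x-z}\,d\mu(x),\qquad Y_j=\begin{pmatrix}q_j&p_j\end{pmatrix},\qquad\text{so that}\quad\psi_j=Y_j\begin{pmatrix}I\\M\end{pmatrix}.
\]
The $r\times2r$ matrices $Y_j$ satisfy \eqref{rec} for $j\ge0$, if we read $A_0^*Y_{-1}$ as $\begin{pmatrix}-p_0^{-*}&0\end{pmatrix}$. Let
\[
T_n=\begin{pmatrix}Y_n\\A_n^*Y_{n-1}\end{pmatrix},\qquad J=\begin{pmatrix}0&-I\\I&0\end{pmatrix},\qquad\mathcal K_n(z,w)=\sum_{j<n}Y_j(w)^*Y_j(z).
\]
We have $T_0^*JT_0=J$, and summing the recurrence gives the Christoffel--Darboux formula
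\begin{equation}\label{CD}
T_n(w)^*JT_n(z)=J+(z-\overline w)\mathcal K_n(z,w).
\end{equation}
In particular $T_n(\xi)$ is invertible and $T_n(\xi)J^{-1}T_n(\xi)^*=J^{-1}$. The upper left block of this identity is
\begin{equation}\label{lagr}
Y_n(\xi)J^{-1}Y_n(\xi)^*=0.
\end{equation}

The matrices $\psi_j(\zeta)^*$ are the Fourier coefficients of $(x-\overline\zeta)^{-1}I$ with respect to the $p_j$. Hence
\begin{equation}\label{Ddef}
D_n(\zeta)=\int\frac{d\mu(x)}{|x-\zeta|^2}-\sum_{j<n}\psi_j(\zeta)^*\psi_j(\zeta)\ge0
\end{equation}
is the error in the best approximation of that function by matrix polynomials of degree less than $n$.

\subsection{Rescaling}\label{sec32}

By Fatou's theorem, $\Im M(\xi+z/\tau)\to\pi I$ as $\tau\to\infty$, locally uniformly for $\Im z>0$. With $C_\tau=\Re M(\xi+i/\tau)$ it follows that
\begin{equation}\label{Mlim}
M(\xi+z/\tau)-C_\tau\to\pm i\pi I,\qquad\pm\Im z>0.
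\end{equation}
We change basis by means of
\[
G_\tau=\frac1{\sqrt{2\pi}}\begin{pmatrix}I&I\\C_\tau+i\pi I&C_\tau-i\pi I\end{pmatrix},\qquad iG_\tau^*JG_\tau=\sj:=\begin{pmatrix}I&0\\0&-I\end{pmatrix}.
\]
Define
\[
S_n(z)=G_\tau^{-1}T_n(\xi)^{-1}T_n(\xi+z/\tau)G_\tau,\qquad h_j=\tau^{-1}G_\tau^*Y_j(\xi)^*Y_j(\xi)G_\tau\ge0.
\]
Both depend on $\tau$, which we suppress. We have
\begin{equation}\label{YS}
Y_j(\xi+z/\tau)G_\tau=Y_j(\xi)G_\tau S_j(z),
\end{equation}
and so \eqref{CD} becomes
\begin{equation}\label{CDS}
S_n(w)^*\sj S_n(z)=\sj+i(z-\overline w)\sum_{j<n}S_j(w)^*h_jS_j(z).
\end{equation}
Taking $w=0$ and using \eqref{lagr}, we find
\begin{equation}\label{prod}
S_0=I,\qquad S_{j+1}(z)=(I+iz\sj h_j)S_j(z),\qquad h_j\sj h_j=0.
\end{equation}
Thus $\det S_n=1$. Since $G_\tau\binom{I}{-I}=i\sqrt{2\pi}\binom0I$, we recover the kernel from
\begin{equation}\label{LS}
2\pi i(z-\overline w)L_{n,\tau}(z,w)=\begin{pmatrix}I&-I\end{pmatrix}S_n(w)^*\sj S_n(z)\begin{pmatrix}I\\-I\end{pmatrix}.
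\end{equation}

Finally, let $\zeta=\xi+z/\tau$ be non-real and put $m_\tau(z)=G_\tau^{-1}\binom I{M(\zeta)}$. Then $m_\tau^*\sj m_\tau=2\Im M(\zeta)$, and \eqref{Ddef} and \eqref{CDS} give
\begin{equation}\label{weyl}
m_\tau(z)^*S_n(z)^*\sj S_n(z)m_\tau(z)=2\Im\zeta\;D_n(\zeta).
\end{equation}
By \eqref{Mlim}, $m_\tau(z)$ tends to $\sqrt{2\pi}\binom I0$ for $\Im z>0$ and to $\sqrt{2\pi}\binom0I$ for $\Im z<0$.

\subsection{The limit is block diagonal}\label{sec33}

\begin{proposition}\label{prop:diag}
Let $(n,\tau)$ run through a sequence with $\tau\to\infty$ and $K_n(\xi,\xi)=\mathcal O(\tau)$. Then $\sum_{j<n}h_j$ is bounded and its off-diagonal blocks tend to zero. The functions $S_n$ form a normal family. Each limit is equal to $\diag(\Theta_+,\Theta_-)$ for an inner pair $\Theta$ of exponential type. Along the corresponding subsequence, $L_{n,\tau}\to\sK_\Theta$ and
\begin{equation}\label{Dlim}
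\frac{|\Im z|}\tau\,D_n\Big(\xi+\frac z\tau\Big)\to\pi\,\Theta_\pm(z)^*\Theta_\pm(z),\qquad\pm\Im z>0.
\end{equation}
\end{proposition}

\begin{proof}
It is convenient to allow a real index. For $t=l+s$ with $l$ an integer and $0\le s\le1$, put
\[
S_t=(I+isz\sj h_l)S_l,\qquad\mathcal H_t=\sum_{j<l}h_j+sh_l.
\]
Then $\det S_t=1$, $S_t'(0)=i\sj\mathcal H_t$ and $\|S_t(z)\|\le\exp(|z|\tr\mathcal H_t)$. Because $h_l\sj h_l=0$, the expression $S_t(w)^*\sj S_t(z)$ is affine in $s$. Hence the inequalities contained in \eqref{CDS} and \eqref{weyl} hold for real $t$ as well.

Suppose first that $\tau\to\infty$ and that $t$ varies in such a way that $\tr\mathcal H_t$ stays bounded. Then the $S_t$ form a normal family. Let $S$ be a limit, with $r\times r$ blocks $S_{ab}$. It is entire of exponential type, and $S(0)=I$. From \eqref{CDS} we get
\begin{equation}\label{jineq}
S(\overline z)^*\sj S(z)=\sj,\qquad\pm\big(\sj-S(z)^*\sj S(z)\big)\ge0\quad\text{for }\pm\Im z\ge0.
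\end{equation}
For $\Im z\le0$, the upper left block of \eqref{jineq} gives $S_{11}^*S_{11}-S_{21}^*S_{21}\ge I$. For $\Im z>0$, the limit of \eqref{weyl} gives $S_{11}^*S_{11}-S_{21}^*S_{21}\ge0$.

The meromorphic function $S_{21}S_{11}^{-1}$ therefore has norm at most one in the whole plane. Its singularities are removable, and by Liouville's theorem it is constant. It vanishes at the origin, so $S_{21}=0$. The identity in \eqref{jineq} then gives $S_{12}=0$. The inequalities in \eqref{jineq}, together with $\det S=1$, say that $(S_{11},S_{22})$ is an inner pair. In particular the off-diagonal blocks of $\mathcal H_t=-i\sj S_t'(0)$ tend to zero.

Now suppose that $\tr K_n(\xi,\xi)\le b\tau$. We claim that $\tr\mathcal H_n\le2\pi b+1$ for large $\tau$. If not, then along a subsequence we can choose $t\le n$ with $\tr\mathcal H_t=2\pi b+1$. By what we just proved,
\[
\tr\mathcal H_t=\tr\left[\begin{pmatrix}I&-I\end{pmatrix}\mathcal H_t\begin{pmatrix}I\\-I\end{pmatrix}\right]+o(1)\le\frac{2\pi}\tau\tr K_n(\xi,\xi)+o(1)\le2\pi b+o(1),
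\]
which is a contradiction.

So the first part applies with $t=n$. The limits of $L_{n,\tau}$ and $D_n$ follow from \eqref{LS} and \eqref{weyl}.
\end{proof}

\subsection{A polynomial inequality on the scale $1/n$}

The next lemma takes the place of a local Szeg\H{o} condition. Its proof combines two classical tools, the two constants theorem and the Marcinkiewicz integral \cite{Zyg}.

\begin{lemma}\label{lem:poly}
Let $F\subset\R$ be bounded and measurable. Almost every $\xi\in F$, and every interior point $\xi$ of $F$, has the following property. For each $\varepsilon>0$ there are $\delta>0$ and $N\ge2$ such that the following holds for $n\ge N/\delta$. If $f$ is a vector polynomial with $\int_F|f|^2dx\le1$, and
\[
u=\log^+\frac{|f|^2}n,\qquad\kappa_0=\frac{1+\varepsilon}\pi\int_{|x-\xi|\ge\delta}\frac{u(x)}{(x-\xi)^2}\,dx,
\]
then $u(\xi+iy)\le|y|\kappa_0$ for $|y|\ge N/n$, and $u(\xi)\le CN\kappa_0/n$. Here $C$ is an absolute constant.
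\end{lemma}

\begin{proof}
The function $u$ is continuous, non-negative and subharmonic, with logarithmic growth. In both half-planes it is bounded by its Poisson integral. Put
\[
\kappa=\frac1\pi\int_\R\frac{u(x)\,dx}{(x-\xi)^2+(N/n)^2}<\infty,\qquad u^*(x,R)=\max_{|z-x|\le R}u(z).
\]
Then $u(\xi+iy)\le|y|\kappa$ for $|y|\ge N/n$. We bound $u^*(\xi,R)$ by a constant times the area mean of $u$ over $|z-\xi|\le2R$, and insert the Poisson bound. This gives
\begin{equation}\label{ustar}
u^*(\xi,R)\le C\int_\R\frac{R\,u(x)\,dx}{(x-\xi)^2+R^2}\le CR\kappa,\qquad R\ge N/n,
\end{equation}
with absolute constants. It therefore suffices to prove $\kappa\le\kappa_0$.

For $\delta_0>0$ consider the compact set
\[
F_1=\{x:\ |F\cap[x-s,x+s]|\ge s\text{ for all }0<s\le\delta_0\}.
\]
Every density point of $F$ lies in $F_1$ when $\delta_0$ is small enough. By Chebyshev's inequality, $u$ vanishes on $F$ outside a set of measure at most $1/n$. So if $x_1\in F_1$ and $2/n\le s\le\delta_0$, then $u$ vanishes on a subset of $[x_1-s,x_1+s]$ of measure at least $s/2$.

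The two constants theorem in the upper half of the disk $|z-x_1|<4s$ gives $u\le(1-c)u^*(x_1,4s)$ on the disk $|z-x_1-is|\le s/2$, with an absolute $c>0$. That disk lies within distance $3s$ of every point $z$ with $|z-x_1|\le s$. Taking area means we get $u^*(x_1,s)\le(1-c/36)\,u^*(x_1,4s)$. By iteration there is an absolute $\lambda\in(0,1]$ with
\begin{equation}\label{holder}
u^*(x_1,s)\le C(s/R)^\lambda u^*(x_1,R),\qquad x_1\in F_1,\quad2/n\le s\le R\le\delta_0.
\end{equation}

Let $d(x)$ be the distance from $x$ to $F_1$. For $x\notin F_1$ we have $\int_{F_1}|x-\xi|^{-1-\lambda}d\xi\le2\lambda^{-1}d(x)^{-\lambda}$. By Fubini's theorem,
\begin{equation}\label{marc}
\int_{|x-\xi|<1}\frac{d(x)^\lambda}{|x-\xi|^{1+\lambda}}\,dx<\infty
\end{equation}
for almost every $\xi\in F_1$. At an interior point of $F$, \eqref{marc} is trivial for small $\delta_0$. Letting $\delta_0$ run through a sequence tending to zero, we see that it is enough to treat points $\xi\in F_1$ that satisfy \eqref{marc}.

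Let $2\delta\le\delta_0$ and $|x-\xi|<\delta$. We apply \eqref{holder} with $x_1$ the point of $F_1$ nearest to $x$, with $s=d(x)+2/n$ and $R=R(x)=|x-\xi|+N/n$. Since $u^*(x_1,R)\le u^*(\xi,3R)$, \eqref{ustar} gives
\[
u(x)\le C\kappa\,(d(x)+2/n)^\lambda R(x)^{1-\lambda}.
\]
The interval $|x-\xi|<\delta$ thus contributes to $\kappa$ at most
\[
C\kappa\int_{|x-\xi|<\delta}\frac{(d(x)+2/n)^\lambda}{R(x)^{1+\lambda}}\,dx\le C'\kappa\left(\int_{|x-\xi|<\delta}\frac{d(x)^\lambda}{|x-\xi|^{1+\lambda}}\,dx+N^{-\lambda}\right).
\]
For small $\delta$ and large $N$ this is at most $\varepsilon\kappa/(1+\varepsilon)$. The remaining contribution is at most $\kappa_0/(1+\varepsilon)$. Hence $\kappa\le\kappa_0$.
\end{proof}

\subsection{Chebyshev polynomials and regularity}

Here $E=\operatorname{supp}\mu$ is compact with positive capacity, and $\widehat E$ is its convex hull. Let $t_n$ be the least supremum norm on $E$ of a monic polynomial of degree $n$. Let $Q_n$ be the extremal polynomial divided by $t_n$.

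We use the following standard facts, see \cite{CSZ}. The polynomial $Q_n$ is real and $t_n^{1/n}\to\capa E$. The set $E_n=Q_n^{-1}([-1,1])$ satisfies $E\subset E_n\subset\widehat E$, and $\capa E_n=(t_n/2)^{1/n}$. Its Green function $g_n$ is given by $Q_n=\frac12(v+v^{-1})$ with $|v|=e^{ng_n}$. It follows that
\begin{equation}\label{Qbounds}
\sinh(ng_n)\le|Q_n|\le e^{ng_n}\le e^{ng}.
\end{equation}
Outside $\widehat E$, the function $g-g_n$ is non-negative and harmonic, and its value at infinity tends to zero. So $g_n\to g$ there, by Harnack's inequality.

\begin{lemma}\label{lem:cheb}
\begin{itemize}
\item[\rm(a)] For $\zeta\notin\widehat E$ we have $D_n(\zeta)\le|Q_n(\zeta)|^{-2}\int|x-\zeta|^{-2}d\mu(x)$.
\item[\rm(b)] For $\xi\in\R$ and $y>0$ we have $\liminf_n|Q_n(\xi\pm iy/n)|\ge\sinh(\pi\rho(\xi)y)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), we approximate $(x-\overline\zeta)^{-1}$ by the polynomial $(1-Q_n(x)/Q_n(\overline\zeta))/(x-\overline\zeta)$ and use $|Q_n|\le1$ on $E$.

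For (b), note that $g_n$ is positive and harmonic in the upper half-plane, so $g_n(\xi+iy)/y$ is non-increasing in $y$. For fixed $y_0>0$ and large $n$ we get
\[
ng_n(\xi+iy/n)\ge\frac y{y_0}\,g_n(\xi+iy_0)\to\frac y{y_0}\,g(\xi+iy_0).
\]
Now let $y_0\to0$ and use \eqref{rhodef} and \eqref{Qbounds}.
\end{proof}

\begin{lemma}\label{lem:root}
If $\mu$ is regular, then $\limsup_n\frac1n\log\|K_n(x,x)\|\le2g(x)$ for every real $x$.
\end{lemma}

\begin{proof}
For $z\notin\widehat E$, orthogonality gives
\[
\psi_n(z)p_n(\overline z)^*=\int\frac{p_n(x)\,d\mu(x)\,p_n(x)^*}{x-z}.
\]
The numerical range of the right-hand side lies in the convex hull of $\{(x-z)^{-1}:x\in\widehat E\}$, which does not contain zero. So this matrix has an inverse that is bounded in $n$. Since $\psi_n^*\psi_n\le D_n$, Lemma \ref{lem:cheb}(a) shows that all singular values of $p_n(z)/Q_n(z)$ are bounded below, locally uniformly outside $\widehat E$.

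The function $\log|\det(p_n/Q_n)|$ is harmonic outside $\widehat E$, including at infinity. By the minimum principle it is bounded below, uniformly in $n$, outside any neighborhood of $\widehat E$. Its value at infinity is $r\log t_n-\frac12\log\det\Gamma_n$, which is $o(n)$ by regularity. By Harnack's inequality it is $o(n)$ locally uniformly. Together with the lower bound on the singular values and \eqref{Qbounds}, this gives
\[
\|p_n(z)\|\le e^{ng(z)+o(n)},\qquad z\notin\widehat E.
\]

The functions $\frac1n\log\tr K_n(z,z)$ are subharmonic. By the maximum principle they are locally bounded above, uniformly in $n$. Their upper limit at a real point $x$ is therefore at most the mean of $2g$ over any circle centered at $x$. These means tend to $2g(x)$ as the radius tends to zero.
\end{proof}

\subsection{Model spaces}\label{sec36}

This subsection prepares the proof of Theorem \ref{thm:all}. Let $d\mu_0=\frac2\pi\sqrt{1-x^2}\,I\,dx$ on $[-1,1]$, and write $x=\frac12(\zeta+\zeta^{-1})$. The map
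\[
\mathcal Uh(x)=\frac{\zeta h(\zeta)-\zeta^{-1}h(\zeta^{-1})}{\zeta-\zeta^{-1}}
\]
sends $\zeta^j$ to the $j$th Chebyshev polynomial of the second kind. It is therefore an isometry from the Hardy space $H^2$ of row vector functions on the unit disk into $L^2(\mu_0)$.

An \emph{elementary factor} is a function $b(\zeta)=\zeta vv^*+I-vv^*$, with $v$ a unit column vector. Both $\zeta I$ and $\zeta b^{-1}$ are products of elementary factors. For a product $\Phi=b_l\cdots b_1$, the rows $v_i^*b_{i-1}\cdots b_1$ form an orthonormal basis of $H^2\ominus H^2\Phi$. Let $V_\Phi$ be the image of this space under $\mathcal U$.

For a measure $\nu\ge\mu_0$ we put $K[\Phi,\nu](z,w)=\sum f_i(w)^*f_i(z)$, where the $f_i$ form a basis of $V_\Phi$ that is orthonormal in $L^2(\nu)$. Thus $K[\zeta^nI,\nu]$ is the kernel $K_n$ of $\nu$. With $y=\frac12(\omega+\omega^{-1})$, a telescoping sum gives
\begin{equation}\label{model}
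K[\Phi,\mu_0](x,y)=\sum_{\alpha,\beta=\pm1}\frac{\alpha\beta\,\zeta^\alpha\overline\omega^\beta}{(\zeta-\zeta^{-1})(\overline\omega-\overline\omega^{-1})}\;\frac{I-\Phi(\omega^\beta)^*\Phi(\zeta^\alpha)}{1-\zeta^\alpha\overline\omega^\beta}.
\end{equation}

We call an inner pair \emph{finite} if
\begin{equation}\label{finite}
\Theta_+(z)=\prod_{j=1}^le^{ic_jz\Pi_j^+},\qquad\Theta_-(z)=\prod_{j=1}^le^{-ic_jz\Pi_j^-},
\end{equation}
with $c_j>0$ and orthogonal projections $\Pi_j^\pm$ of rank one. In the next two lemmas, $\nu$ is the sum of $\mu_0$ and finitely many point masses in $(1,\infty)$.

\begin{lemma}\label{lem:model}
Let $\Theta$ be a finite inner pair, and let $d$ be at least the number of point masses of $\nu$. There are functions $\Phi_\tau$, each equal to $\zeta^d$ times a product of elementary factors, such that
\[
\frac2{\pi\tau}K[\Phi_\tau,\nu]\Big(\frac z\tau,\frac w\tau\Big)\to\sK_\Theta(z,w)\qquad\text{as }\tau\to\infty.
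\]
\end{lemma}

\begin{proof}
Choose a reflection $I-2v_jv_j^*$ that conjugates $\Pi_j^+$ to $\Pi_j^-$. The elementary factor $b_j$ with vector $v_j$ satisfies $b_j(-i)^{-1}b_j(i)=I-2v_jv_j^*$. Hence there is a rank one orthogonal projection $\Pi_j$ with $b_j(\mp i)^{-1}\Pi_jb_j(\mp i)=\Pi_j^\pm$ for both signs. Take multiples $N_j$ of $4$ with $N_j/\tau\to c_j$, and put
\[
\Phi_\tau=\zeta^d\prod_{j=1}^l\zeta b_j^{-1}\big(\zeta^{N_j}\Pi_j+I-\Pi_j\big)b_j.
\]
For $x=z/\tau$ we take $\zeta=-ie^{i\arcsin x}$. Then $\Phi_\tau(\zeta^{\pm1})\to(\mp i)^{d+l}\Theta_\pm(z)$. In \eqref{model} the two terms with $\alpha\ne\beta$ stay bounded. The other two, divided by $\tau$, tend to $\frac\pi2\sK_\Theta(z,w)$. This proves the lemma for $\nu=\mu_0$.

In general, $K[\Phi_\tau,\mu_0]-K[\Phi_\tau,\nu]$ is a positive kernel, because $\nu\ge\mu_0$. By the Cauchy--Schwarz inequality and Vitali's theorem, it suffices to show that it is $o(\tau)$ at each diagonal point $(z/\tau,z/\tau)$.

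Let $s$ be a scalar polynomial of degree $k\le d$ that vanishes at the point masses and has $s(0)=1$. Put $\Phi'=\zeta^{-k}\Phi_\tau$. Under $\mathcal U$, multiplication by $2x$ corresponds to the sum of the forward and the backward shift. Hence $sV_{\Phi'}\subset V_{\Phi_\tau}$.

Fix a column vector $e$ and let $f=e^*K[\Phi',\mu_0](\cdot,z/\tau)$. Then
\[
a_\tau:=f(z/\tau)e=\|f\|_{\mu_0}^2,\qquad a_\tau/\tau\to\tfrac\pi2e^*\sK_\Theta(z,z)e.
\]
For fixed $\varepsilon>0$, \eqref{model} gives $|f(x)|=\mathcal O((1-x^2)^{-1/2})$ on $\varepsilon\le|x|<1$, uniformly in $\tau$. Therefore $\|sf\|_\nu^2\le(1+C\varepsilon)a_\tau+\mathcal O(1)$, with $C$ independent of $\varepsilon$. The extremal property of the kernel gives
\[
e^*K[\Phi_\tau,\nu]\Big(\frac z\tau,\frac z\tau\Big)e\ge\frac{|s(z/\tau)|^2a_\tau^2}{(1+C\varepsilon)a_\tau+\mathcal O(1)}.
\]
We divide by $\tau$, let $\tau\to\infty$, and then let $\varepsilon\to0$. This is the required lower bound.
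\end{proof}

\begin{lemma}\label{lem:mass}
Let $\Phi$ be $\zeta^d$ times a product of elementary factors, with $d\ge1$, and let $n$ be sufficiently large. Then $K[\Phi,\nu]$ is a limit of kernels $K_n$ of measures $\nu+\eta$, where $\eta$ consists of finitely many point masses in $(1,\infty)$ and the moments of $\eta$ of order at most $2d-2$ tend to zero.
\end{lemma}

\begin{proof}
Let $b$ be an elementary factor with vector $v$. Then $V_{b\Phi}$ is spanned by $V_\Phi$ and $\mathcal U(v^*\Phi)$. For $y>1$ put $\zeta=y+\sqrt{y^2-1}$ and $a(y)=\Phi(\zeta)^{-1}v$. The inverse of an elementary factor is a contraction for $\zeta>1$, so $|a(y)|\le y^{-d}$.

Consider the functionals $\ell_y(f)=f(y)a(y)$ on $V_{b\Phi}$. Each basis row $h$ of $H^2\ominus H^2\Phi$ satisfies $h(\zeta)\Phi(\zeta)^{-1}=\mathcal O(\zeta^{-1})$ as $\zeta\to\infty$. So, as $y\to\infty$, $\ell_y$ tends to the functional $\ell$ that vanishes on $V_\Phi$ and equals $1$ on $\mathcal U(v^*\Phi)$.

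Let $\eta_y$ be the point mass $y\,a(y)a(y)^*$ placed at $y$. Its moments of order at most $2d-2$ are $\mathcal O(1/y)$. On $V_{b\Phi}$ we have
\[
\|f\|_{\nu+\eta_y}^2=\|f\|_\nu^2+y\,|\ell_y(f)|^2.
\]
The formula for the inverse of a rank one perturbation shows that the reproducing kernel for this norm tends to the reproducing kernel of $\ker\ell=V_\Phi$. That is,
\[
K[b\Phi,\nu+\eta_y]\to K[\Phi,\nu]\qquad\text{as }y\to\infty.
\]

For large $n$, $\zeta^n\Phi^{-1}$ is a product of elementary factors. We repeat the step above once for each of them, each time with the enlarged measure in place of $\nu$. We end with $\zeta^nI$, and the error in each step can be made as small as we wish.
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{thm:class}}\label{sec41}

We may assume $W(\xi)=I$. The statement about kernels is contained in Proposition \ref{prop:diag}.

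Write $Y_n(\xi)G_\tau=\begin{pmatrix}Z_+&Z_-\end{pmatrix}$. By \eqref{lagr} we have $Z_+Z_+^*=Z_-Z_-^*$. Since $Y_n(\xi)$ has rank $r$, the matrix $Z_+$ is invertible and $U_n=Z_+^{-1}Z_-$ is unitary. From \eqref{YS},
\begin{equation}\label{pS}
i\sqrt{2\pi}\,Z_+^{-1}p_n\Big(\xi+\frac z\tau\Big)=\begin{pmatrix}I&U_n\end{pmatrix}S_n(z)\begin{pmatrix}I\\-I\end{pmatrix}.
\end{equation}
Along a subsequence on which $S_n$ and $U_n$ converge, this gives \eqref{Plim}. \qed

\subsection{Proof of Theorem \ref{thm:all}}\label{sec42}

We use Potapov's theorem \cite{Pot}, see also \cite{AD}. It says that an entire matrix function that is contractive in the upper half-plane, unitary on $\R$ and equal to $I$ at the origin is the value at $t=a$ of the solution of
\[
\partial_tZ=izH(t)Z,\qquad Z(0)=I,
\]
for some $a\ge0$ and some measurable $H(t)\ge0$ with $\tr H(t)=1$. Its determinant is $e^{iaz}$.

For an inner pair, this applies to $\Theta_+(z)$ and to $\Theta_-(-z)$, with the same $a$. We approximate both functions $H$ by step functions, split each step into rank one pieces by the Lie product formula, and pass to a common partition of $[0,a]$. This shows that every inner pair is a limit of finite pairs \eqref{finite}. Choose a sequence $\Theta^{(k)}$ of finite pairs such that every inner pair is the limit of a subsequence.

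We construct measures $\nu_k=\nu_{k-1}+\eta_k$, starting from $\nu_0=\mu_0$, together with increasing $n_k$ and with $\tau_k\ge k$. We require that the moments of $\eta_k$ of order at most $k$ have norm at most $2^{-k}$, and that the kernels of $\nu_k$ at $\xi=0$ satisfy
\begin{equation}\label{induct}
\max_{|z|,|w|\le j}\big\|L_{n_j,\tau_j}(z,w)-\sK_{\Theta^{(j)}}(z,w)\big\|<\frac1j,\qquad j=1,\dots,k.
\end{equation}

At step $k$, take $d$ larger than $k$, than $n_{k-1}$, and than the number of point masses of $\nu_{k-1}$. Lemma \ref{lem:model} with a large $\tau_k$, followed by Lemma \ref{lem:mass}, gives $n_k$ and $\eta_k$ such that \eqref{induct} holds for $j=k$. The moments of $\eta_k$ of order at most $2d-2$ can be taken arbitrarily small. Since $K_n$ depends continuously on the moments of order at most $2n-2$, the inequalities with $j<k$ are preserved.

The measure $\mu=\mu_0+\sum_k\eta_k$ has finite moments. It satisfies \eqref{induct} for every $j$, with $\le$ in place of $<$. The theorem follows. \qed

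\subsection{Proofs of Theorem \ref{thm:reg} and Corollary \ref{cor:zeros}}\label{sec43}

Let $F$ be a bounded set of positive measure with $d\mu\ge c\,\mathbf 1_FI\,dx$ for some $c>0$. Almost all bulk points are covered by countably many such sets. It is therefore enough to treat a bulk point $\xi\in F$ that has the property of Lemma \ref{lem:poly}. This includes the second case of the theorem, where $F$ is an interval around $\xi$. As before we may assume $W(\xi)=I$.

We have $\|K_n(z,z)\|=\max|f(z)|^2$, where $f$ runs over the row polynomials of degree less than $n$ with $\|f\|_\mu\le1$. Such an $f$ is bounded by a constant on a subset of $F$ of measure at least $|F|/2$. The Remez inequality \cite{BE} gives
\begin{equation}\label{remez}
\|K_n(x,x)\|\le C^n(1+|x|)^{2n},\qquad x\in\R.
\end{equation}
We apply Lemma \ref{lem:poly} to $\sqrt c\,f$. Its quantity $\kappa_0$ is at most $n\kappa_n$, where
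\[
\kappa_n=\frac{1+\varepsilon}{\pi n}\int_{|x-\xi|\ge\delta}\frac{\log^+\big(c\|K_n(x,x)\|\big)}{(x-\xi)^2}\,dx,
\]
and $\kappa_n$ is bounded by \eqref{remez}. We obtain $K_n(\xi,\xi)=\mathcal O(n)$ and
\begin{equation}\label{upper}
\|L_{n,n}(iy,iy)\|\le c^{-1}e^{\kappa_n|y|},\qquad|y|\ge N.
\end{equation}

\begin{proof}[Proof of part (a)]
Proposition \ref{prop:diag} applies with $\tau=n$. Let $\diag(\Theta_+,\Theta_-)$ be any limit of $S_n$ along a subsequence. By \eqref{Mlim}, \eqref{Dlim} and Lemma \ref{lem:cheb},
\[
\|\Theta_\pm(\pm iy)\|\le\frac1{\sinh(\pi\rho y)},\qquad y>0.
\]
The matrices $\Theta_\pm$ are invertible, so $\rho<\infty$.

We use the following form of the Phragm\'en--Lindel\"of principle \cite[Theorem 6.2.4]{Boas}. If an entire function $\phi$ of exponential type satisfies $|\phi|\le1$ on $\R$ and $\limsup_{y\to\infty}y^{-1}\log|\phi(iy)|\le0$, then $|\phi|\le1$ in the upper half-plane. It gives
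\begin{equation}\label{lower}
\|e^{\mp i\pi\rho z}\Theta_\pm(z)\|\le1,\qquad\pm\Im z\ge0.
\end{equation}
Since $\Theta_-(iy)=\Theta_-(-iy)^{-*}$, we find for $y>0$ that
\begin{equation}\label{Kiy}
\sK_\Theta(iy,iy)=\frac{\Theta_-(iy)^*\Theta_-(iy)-\Theta_+(iy)^*\Theta_+(iy)}{4\pi y}\ge\frac{\sinh(2\pi\rho y)}{2\pi y}\,I.
\end{equation}
Letting $y\to0$ we get $\sK_\Theta(0,0)\ge\rho I$.
\end{proof}

\begin{proof}[Proof of part (b)]
By Lemma \ref{lem:root}, the bound \eqref{remez} and Fatou's lemma,
\[
\limsup_{n\to\infty}\kappa_n\le\frac{1+\varepsilon}\pi\int_\R\frac{2g(x)}{(x-\xi)^2}\,dx=2\pi\rho(1+\varepsilon).
\]
From \eqref{upper} and the identity in \eqref{Kiy},
\[
\|\Theta_-(iy)\|^2\le1+4\pi c^{-1}y\,e^{2\pi\rho(1+\varepsilon)y},\qquad y\ge N.
\]
Here $\varepsilon>0$ is arbitrary. By the Phragm\'en--Lindel\"of principle, $e^{i\pi\rho z}\Theta_-(z)$ is bounded in the upper half-plane. By \eqref{lower} it is bounded in the lower half-plane. Hence it is constant, and equal to $I$. The same argument with $y\le-N$ gives $\Theta_+(z)=e^{i\pi\rho z}I$.

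All subsequential limits coincide, so
\begin{equation}\label{Slim}
S_n(z)\to\diag\big(e^{i\pi\rho z}I,\,e^{-i\pi\rho z}I\big),
\end{equation}
and \eqref{sine} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
Formula \eqref{Pasymp} follows from \eqref{pS} and \eqref{Slim}. Consider a subsequence on which $U_n\to U$. By Hurwitz's theorem, the numbers $n(x_{k,n}-\xi)$ tend to the zeros of $\det(e^{2\pi i\rho z}I-U)$. These zeros form a set of period $1/\rho$ with exactly $r$ points in each period, counted with multiplicity. Hence $n(x_{k+r,n}-x_{k,n})\to1/\rho$ along the subsequence, and therefore along the full sequence.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:nc} and \ref{thm:erg}}\label{sec44}

\begin{proof}[Proof of Theorem \ref{thm:nc}]
We assume $W(\xi)=I$ and take $\tau=n$. We first show that in both cases
\begin{equation}\label{Hconv}
\sum_{j<n}h_j=\frac1nG_n^*\mathcal K_n(\xi,\xi)G_n\to\pi\diag(H_+,H_-)
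\end{equation}
for some $H_\pm\ge0$.

In case (a), Proposition \ref{prop:diag} applies because $L_{n,n}(0,0)$ is bounded. An inner pair is determined by its kernel. Indeed, $2\pi iz\,\sK_\Theta(z,0)=\Theta_+(z)-\Theta_-(z)$. If $\Theta$ and $\widetilde\Theta$ have the same kernel, then $\Theta_+-\widetilde\Theta_+=\Theta_--\widetilde\Theta_-$ is bounded in both half-planes, and so it is zero. Thus $S_n$ converges to a block diagonal limit. Taking the derivative at $z=0$ gives \eqref{Hconv}.

In case (b), $G_n$ tends to an invertible matrix $G_\infty$, and
\[
\sqrt{2\pi}\,Y_j(\xi)G_\infty=\begin{pmatrix}\psi_j(\xi+i0)&\psi_j(\xi-i0)\end{pmatrix}.
\]
By \eqref{Hdef}, the diagonal blocks of the positive semidefinite matrix $\frac1nG_\infty^*\mathcal K_n(\xi,\xi)G_\infty$ tend to $\pi H_\pm$. So this matrix is bounded, and $K_n(\xi,\xi)=\mathcal O(n)$. Its off-diagonal blocks tend to zero by Proposition \ref{prop:diag}. This gives \eqref{Hconv}, with $H_\pm$ as in \eqref{Hdef}.

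Next fix $0<t\le1$. By \eqref{Mlim} we have $C_{\lfloor tn\rfloor}-C_n\to0$, and hence $G_{\lfloor tn\rfloor}^{-1}G_n\to I$. It follows from \eqref{Hconv} that
\[
\sum_{j<tn}h_j\to\pi t\diag(H_+,H_-).
\]
We split the product \eqref{prod} into $N$ consecutive groups of about $n/N$ factors. As $n\to\infty$, each group is equal to
\[
I+\frac{i\pi z}N\diag(H_+,-H_-)+\mathcal O(N^{-2})+o(1).
\]
Letting $n\to\infty$ and then $N\to\infty$, we obtain $S_n(z)\to\diag(e^{i\pi zH_+},e^{-i\pi zH_-})$. The traces of $H_\pm$ agree because $\det S_n=1$. Both parts of the theorem follow from \eqref{LS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
We indicate the dependence on $\omega$ by an index. The function $\psi_j^\omega$ is the $(j,0)$ block of the resolvent of the block Jacobi matrix defined by \eqref{rec}. Removing the first block row and column of that matrix gives
\begin{equation}\label{strip}
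M_\omega^{-1}=B_0-z-A_1M_{\sigma\omega}A_1^*,\qquad\psi_{j+1}^\omega=-\psi_j^{\sigma\omega}A_1^*M_\omega.
\end{equation}

By Fubini's theorem, for almost every $\xi$ the following statements hold for almost every $\omega$. The limit $M_\omega(\xi+i0)$ exists. Its imaginary part is $\pi W_\omega$, where $W_\omega$ is the derivative of $\mu_\omega$ at $\xi$. If $W_\omega$ is positive definite, then the conclusion of Theorem \ref{thm:reg}(a) and the bound \eqref{lower} hold at $\xi$. We fix such a $\xi$ and evaluate all functions at $\xi+i0$.

The first identity in \eqref{strip} shows that $M_\omega$ is invertible and that
\[
W_\omega=M_\omega^*A_1W_{\sigma\omega}A_1^*M_\omega.
\]
So the event that $W_\omega$ is positive definite is invariant, and we may assume that it has probability one. The same relation says that
\[
U(\omega)=-W_{\sigma\omega}^{1/2}A_1^*M_\omega W_\omega^{-1/2}
\]
is unitary. The matrices $\chi_j(\omega)=\psi_j^\omega W_\omega^{-1/2}$ satisfy $\chi_{j+1}(\omega)=\chi_j(\sigma\omega)U(\omega)$.

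On $\Omega\times\mathrm U(r)$, with the product of $\mathbb P$ and Haar measure, consider the measure preserving map $\widetilde\sigma(\omega,V)=(\sigma\omega,U(\omega)V)$. With $\phi(\omega,V)=V^*\chi_0(\omega)^*\chi_0(\omega)V$ we have
\begin{equation}\label{birk}
V^*\Big(\frac1n\sum_{j<n}\chi_j(\omega)^*\chi_j(\omega)\Big)V=\frac1n\sum_{j<n}\phi\big(\widetilde\sigma^j(\omega,V)\big).
\end{equation}
By Theorem \ref{thm:reg}(a) and Proposition \ref{prop:diag}, the left-hand side is bounded in $n$ for almost every $\omega$. The function $\tr\phi$ is non-negative and depends only on $\omega$. Since its ergodic averages are bounded, it is integrable.

By Birkhoff's theorem, \eqref{birk} converges for almost every $(\omega,V)$. Hence the limit $H_+$ in \eqref{Hdef} exists for almost every $\omega$. The same argument at $\xi-i0$ gives $H_-$. Theorem \ref{thm:nc}(b) then gives the convergence of the kernels, and \eqref{lower} gives $H_\pm\ge\rho(\xi)I>0$. A second application of Fubini's theorem completes the proof.
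\end{proof}

\end{document}
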